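\documentclass[a4paper, 11pt]{article}
\title{Thom's condition, simultaneous resolution and equivariant blow-Nash triviality in three variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newtheorem{de}{Definition}[section]
\newtheorem{theo}[de]{Theorem}
\newtheorem{prop}[de]{Proposition}
\newtheorem{cor}[de]{Corollary}
\newtheorem{lem}[de]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[de]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\maketitle

\begin{abstract}
We prove that a Nash family of function germs in three variables, with arbitrary singularities, has a simultaneous embedded resolution if and only if it satisfies Thom's condition in the complex domain. The resolution can be chosen compatible with a finite group action and with a real structure. We deduce criteria for equivariant blow-Nash triviality. In particular, a real family whose complex zero set is Whitney equisingular is blow-Nash trivial, whether or not its singularities are isolated.
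\end{abstract}
\footnote{Keywords: blow-Nash triviality, invariant Nash germs, Thom's condition, simultaneous resolution, non-isolated singularities.\\
{\it Mathematics Subject Classification:} 14B05, 14E15, 14E30, 14P20, 32S15.}

\section{Introduction}

T.-C. Kuo introduced blow-analytic equivalence as a real counterpart of the topological equivalence of complex germs (\cite{Kuo}). Its Nash version is due to G. Fichou (\cite{Fi1}), and F. Priziac extended it to germs invariant under a finite group (\cite{Pr1}). A classification for such a relation has two halves. One must separate germs, as is done with zeta functions for simple germs in \cite{Fi2} and for simple invariant germs in \cite{Pr2}. Beyond the simple germs moduli appear, and one must also decide which families are trivial.

Trivializations are usually obtained from a resolution of the whole family. Hironaka's theorem provides one for generic values of the parameter, which gives Kuo's finiteness theorem, but it does not say which values are generic. We would like to read this off the family, and to know whether complex equisingularity forces real triviality (see \cite{FKK} for a survey). The answer is known in two variables (see \cite{KP}). In more variables there are criteria under non-degeneracy or weighted homogeneity assumptions (\cite{FY}, \cite{FP}), and Zariski equisingular families are arc-analytically trivial (\cite{PP}).

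The complex question behind this is to characterize the families which have a simultaneous resolution (\cite{Te2}, \cite{Li}). H. Laufer treated the non-embedded resolution of normal Gorenstein surfaces (\cite{La}). For embedded resolution, the closest result to ours is that of M. Leyton-\'Alvarez, H. Mourtada and M. Spivakovsky (\cite{LMS}): in any dimension, a Newton non-degenerate family of isolated singularities has one if and only if its Milnor number is constant. The topological triviality of $\mu$-constant families in three variables is the subject of the recent preprint \cite{OAI}. For one-dimensional critical sets, topological equisingularity is studied in \cite{Bo}.

In this paper we answer the resolution question for all Nash families $F(x,t)$ in three variables. The singularities may be non-isolated, the germs may be non-reduced, and there may be any number of parameters. We show that $F$ has a simultaneous embedded resolution if and only if
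$$|\partial F/\partial t| \leq C\, |\partial F/\partial x|$$
near the origin in the complex domain, and that the resolution can then be chosen equivariant and real (Theorem \ref{main}). We derive sufficient conditions for equivariant blow-Nash triviality (Theorem \ref{trivial}). Our proof uses that the Milnor fibres are surfaces, and we do not settle the question in four or more variables.
\\

Section \ref{secthom} contains the definitions and the main statement. In section \ref{secmean} we prove a mean value inequality for the volumes of pluricanonical forms in a smooth family. It rests on the cyclic covering construction of E. Viehweg and K. Zuo (\cite{VZ}), and what matters for us is that its constant tends to $1$.

In section \ref{secmodel} we apply it to zeta integrals on a minimal model of the total space. Any degeneration of the model would add volume to the special member, and the inequality leaves no room for this. Only singularities of types $A$, $D$, $E$ escape the argument. They are resolved in section \ref{secADE}. Section \ref{sectriv} constructs the blow-Nash trivializations.

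\section{Thom's condition and simultaneous resolution} \label{secthom}

Let $\K$ be $\R$ or $\C$, let $d\geq 1$, and let a finite group $G$ act linearly on $\K^3$ and trivially on $\K^d$. Throughout,
$$F : (\K^3\times \K^d,0)\to(\K,0),\qquad (x,t)\mapsto F(x,t)=F_t(x),$$
is a nonzero invariant Nash germ, that is, an invariant algebraic power series. We denote by $\Gamma$ the group generated by $G$ and, if $\K=\R$, by complex conjugation. Until section \ref{sectriv}, all spaces are complex.

\begin{de}
The family $F$ satisfies Thom's condition if, for some constant $C$, we have $|\partial F/\partial t|\leq C|\partial F/\partial x|$ near $0$ in $\C^3\times\C^d$.
\end{de}

Equivalently, each $\partial F/\partial t_j$ is integral over the relative Jacobian ideal. This is weaker than Thom's $a_F$ condition along $T:=\{0\}\times\C^d$.

\begin{de}
A simultaneous resolution of $F$ is a projective modification $\sigma : M\to U$ of a neighbourhood of $0$, with $M$ smooth, which is an isomorphism outside $\{F=0\}$ and such that every point of $\sigma^{-1}(0)$ has local coordinates $(y_1,y_2,y_3,t)$ in which $F\circ\sigma$ is a monomial in $y$. It is Nash if it is algebraic over an \'etale neighbourhood of $0$.
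\end{de}

The Jacobian determinant of $\sigma$ is then also a monomial in $y$, up to a unit.

We call a $\Gamma$-stable simple normal crossings (snc) divisor \emph{strict} if distinct components in the same $\Gamma$-orbit are disjoint. A $\Gamma$-stable snc divisor is made strict by blowing up, one orbit at a time, the intersections of the components of the orbit in order of increasing dimension. Let $U^\circ$ be the set of points near which the reduced divisor of $F$ is already snc and strict.

\begin{theo} \label{main}
The family $F$ has a simultaneous resolution if and only if it satisfies Thom's condition. In that case there is one which is Nash, $\Gamma$-equivariant and an isomorphism over $U^\circ$, and for which the reduced divisor of $F\circ\sigma$ is snc and strict.
\end{theo}

Necessity is easy. Differentiating $F\circ\sigma$ with respect to $t_j$ in a chart $(y,t)$ gives
$$\frac{\partial F}{\partial t_j}\circ\sigma=-\sum_i \frac{\partial (x_i\circ\sigma)}{\partial t_j}\cdot\frac{\partial F}{\partial x_i}\circ\sigma ,$$
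and $\sigma$ is proper and surjective. The converse occupies the next three sections.

\section{A mean value inequality} \label{secmean}

For a function $V$ of one complex variable, $\langle V\rangle_\rho$ denotes its mean on the circle of radius $\rho$ centred at $0$, and $\langle V\rangle_0=V(0)$.

Let $0<r<1$ and $\Delta=\{|t|<r^{1/2}\}$. Let $Y\to\Delta$ be a smooth projective family of surfaces with relative canonical bundle $K$, let $s$ be a section of $K^{m}$, and put
$$V(t):=\int_{Y_t}|s|^{2/m}.$$
Let $\nu : Y'\to Y$ be projective, surjective and generically finite, with $Y'$ smooth, such that $\nu^*s=\omega^m$ for a section $\omega$ of $\nu^*K$.

\begin{prop} \label{mean}
Suppose that $Y'\to\Delta$ is smooth outside a finite subset $S$ of $\{|t|\leq r^{3/2}\}$ and that its smooth fibres have second Betti number at most $b$. Then
$$\langle V\rangle_\rho\leq(1+\kappa+\kappa^2)\,\langle V\rangle_r\qquad (0\leq\rho\leq r),$$
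where $\kappa=C_b/(\log r)^2$ and $C_b$ depends only on $b$.
\end{prop}

\begin{proof}
Fix a K\"ahler form on $Y'$ representing a relative polarization. Over $\Delta\setminus S$, the primitive cohomology $H^2(Y'_t)$ is a polarized variation of Hodge structure. Let $\theta : H^{p,q}\to H^{p-1,q+1}$ be its Higgs field in the direction $\partial/\partial t$. We view $\omega$ as a holomorphic section of $H^{2,0}$ and set $u_j:=\|\theta^j\omega\|^2$, for the Hodge norm. Then $u_0$ is a constant multiple of $V$, and $u_3=0$.

We first show that the $u_j$ are bounded near $S$. Twist the exact sequences
$$0\to\Omega^{p-1}_{Y/\Delta}\xrightarrow{\ dt\wedge\ }\Omega^p_Y\to\Omega^p_{Y/\Delta}\to0$$
by $K^{-1}$. Starting from $c_0=1$, their connecting maps give classes $c_j\in H^j(Y,\Omega^{2-j}_{Y/\Delta}\otimes K^{-1})$. The field $\theta$ is the connecting map of the corresponding sequences on $Y'$, and pull-back followed by multiplication by $\omega$ is a morphism between these sequences. Hence $\theta^j\omega$ is the restriction of $\omega\cdot\nu^*c_j$ to $Y'_t$. Represent $c_j$ by a smooth Dolbeault form on $Y$. Since $Y\to\Delta$ is smooth everywhere, the resulting representative of $\theta^j\omega$ is the restriction to $Y'_t$ of a smooth form on $Y'$. The fibres have constant volume, so its $L^2$ norm is bounded near $S$. The harmonic representative has smaller norm, and the claim follows.

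By Griffiths' formula (\cite{Gr}), the curvature of a Hodge bundle on a section $e$ is $\|\theta e\|^2-\|\theta^*e\|^2$. Therefore
$$\partial_t\partial_{\bar t}\,u_j\geq-u_{j+1}$$
outside $S$. Bounded subharmonic functions extend across points, so this holds on $\Delta$ in the sense of distributions. Put $A_j:=\sup_{0<\rho\leq r}\langle u_j\rangle_\rho$. Averaging over rotations shows that $\langle u_j\rangle_{|t|}+A_{j+1}|t|^2$ is subharmonic for $|t|<r$. Thus
$$A_j\leq\langle u_j\rangle_r+r^2A_{j+1}.$$

Finally, the variation is defined on the whole annulus $r^{3/2}<|t|<r^{1/2}$. On the circle $|t|=r$, the Poincar\'e length of $\partial/\partial t$ is $\pi/(r|\log r|)$. The Schwarz lemma for period maps (\cite{Sc}, \S3) bounds $\|\theta\|$ by this length times a constant depending only on the period domain. Hence $r^2u_{j+1}\leq\kappa u_j$ on this circle, and $A_0\leq(1+\kappa+\kappa^2)\langle u_0\rangle_r$. The case $\rho=0$ follows from the continuity of $V$.
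\end{proof}

\section{The minimal model of the family} \label{secmodel}

In this section and the next, $F$ satisfies Thom's condition. We use the terms lc, plt, dlt and klt as in \cite{KM}.

\subsection{Construction}

The germ $F$ and its irreducible factors are algebraic. Normalizing the Zariski closure of their graph, then compactifying and resolving, we obtain a smooth projective variety $X$ with an action of $\Gamma$ and a fixed point $o$. The germ $(X,o)$ is equivariantly identified with $(\C^{3+d},0)$, the function $F$ extends to a morphism $X\to\mathbb{P}^1$, and distinct branches of $\{F=0\}$ at $o$ lie on distinct components. We define $X^\circ$ in the same way as $U^\circ$.

Take an equivariant log resolution of $\{F=0\}$ which is an isomorphism over $X^\circ$ and on which the reduced divisor $D$ of $F$ is strict. Run the $\Gamma$-equivariant minimal model program for $K+D$ over $X$ (\cite{BCHM}, \cite{Pro}). This is possible because, for small $\delta>0$, the boundary $D-\delta F^*(0)$ is klt and numerically equivalent to $D$ over $X$. We obtain an equivariant birational morphism
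$$\pi : W\to X,$$
which is an isomorphism over $X^\circ$. Still writing $D$ for the reduced divisor of $F$, we have the following properties.
\begin{itemize}
\item The pair $(W,D)$ is dlt, and $K_W+D$ is $\pi$-semiample by the base point free theorem. Let $\varphi : W\to W^c$ be the birational contraction over $X$ which it defines.
\item Every component of $D$ is $\Q$-Cartier. Indeed, invariant divisors are $\Q$-Cartier. The components of an orbit remain disjoint, because their intersections would be lc centres and the program is an isomorphism at the generic points of the lc centres of $(W,D)$.
\end{itemize}
Let $D^{(j)}$ be the set of points lying on at least $j$ components of $D$. We also fix a log resolution $\widehat W\to W$, an isomorphism outside $D$, whose exceptional divisors have discrepancy $>-1$ for $(W,D)$.

\subsection{Zeta integrals}

We replace $t$ for a while by parameters which are generic away from $o$. They need not be equivariant. Choose an ample divisor $H$ on $X$ so large that
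$$L:=K_W+D+d\,\pi^*H$$
is the pull-back of an ample divisor on $W^c$, that $H$ is very ample, and that $\mathfrak{m}_o^2(H)$ is globally generated. Take a section $P_0$ of $H$ with $P_0(o)\neq0$, and sections $P_1,\dots,P_d$ which are general subject to
$$\tau_j:=P_j/P_0\equiv t_j \pmod{\mathfrak{m}_o^2}.$$
For small $\tau\in\C^d$, consider the smooth threefold $X_\tau:=\{P_j=\tau_jP_0,\ 1\leq j\leq d\}$.

By Bertini's theorem, the preimage of $X_0$ in $\widehat W$ is transverse to all strata of the divisor of $F$, except possibly above $o$. Near $o$, Thom's condition also holds in the coordinates $(x,\tau)$, so $(F,\tau)$ is a submersion where $F\neq0$. Consequently the projective surfaces $X_\tau\cap\{F=\varepsilon\}$ form a smooth family for $(\tau,\varepsilon)$ small and $\varepsilon\neq0$.

Let $m$ be sufficiently divisible and let $s$ be a nonzero section of $mL$. By adjunction it defines $m$-canonical forms $s_\tau$ on $X_\tau\setminus\{F=0\}$. For a fixed small $\varepsilon_0$ and $0<\delta\leq1$, we set
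$$I(\tau,\delta):=\int_{X_\tau\cap\{0<|F|<\varepsilon_0\}}|F|^{2\delta}\,|s_\tau|^{2/m}.$$
As in \cite{BJ}, the growth of such integrals is governed by the strata of a dlt model. We write $\tau=(\tau_1,\tau')$ and take circle means with respect to $\tau_1$.

\begin{lem} \label{zeta}
After a linear change of $\tau$, depending on $s$, the following hold for every small $r>0$ and all $\tau'$ sufficiently small in terms of $r$.
\begin{enumerate}
\item For $|\tau_1|=r$, the preimage of $X_\tau$ in $\widehat W$ is transverse to all strata. In particular $I(\cdot,\delta)$ is bounded there for each $\delta$.
\item There are constants $A(r)$ and $\eta(r)$, with $\eta(r)\to0$ as $r\to0$, such that
$$\langle I\rangle_\rho\leq(1+\eta(r))\langle I\rangle_r+A(r)\qquad(0\leq\rho\leq r,\ 0<\delta\leq1).$$
\end{enumerate}
\end{lem}

\begin{proof}
The quotient $s_\tau/(dF/F)^m$ is a relative $m$-canonical form on our family of surfaces. Let $V(\tau,\varepsilon)$ be its volume, so that $I(\tau,\delta)$ is the integral of $V(\tau,\varepsilon)|\varepsilon|^{2\delta-2}$ over $|\varepsilon|<\varepsilon_0$.

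Extract an $m$-th root of this form and resolve the covering. The result is smooth over the complement of an algebraic hypersurface of $\C^d\times\C^*$, whose closure meets $\{\varepsilon=0\}$ in a proper algebraic subset of $\C^d$. The values of $\tau$ at which transversality fails also lie in a proper algebraic subset. Choose a $\tau_1$-axis which is not contained in the union of these two subsets. This gives the first assertion.

For small $r$, and $(\tau',\varepsilon)$ small in terms of $r$ with $\varepsilon\neq0$, the hypersurface misses the annulus $r^{3/2}\leq|\tau_1|\leq r^{1/2}$. Proposition \ref{mean} then applies to the $\tau_1$-disc, with a fixed $b$. Integrate its conclusion against $|\varepsilon|^{2\delta-2}$. The remaining values of $\varepsilon$ are bounded away from $0$ and contribute at most a constant $A(r)$.
\end{proof}

\subsection{The local structure of the model}

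Let $w\in\pi^{-1}(o)$, and let $D_1,\dots,D_k$ be the components of $D$ through $w$. Let $\widetilde W\to(W,w)$ be the smallest covering of analytic germs, \'etale in codimension one, on which $K_W$ and the $D_i$ become Cartier. It is Galois and \'etale outside $D$. The germ $\widetilde W$ is klt, hence Cohen--Macaulay, hence Gorenstein. We choose equations $y_i$ for the preimages of the $D_i$ such that $F=y_1^{N_1}\cdots y_k^{N_k}$.

\begin{lem} \label{flat}
The map $(y,\tau) : \widetilde W\to\C^k\times\C^d$ is flat. Every intersection of the divisors $\{y_i=0\}$, $\{\tau_j=0\}$ is reduced and Gorenstein. In particular the fibre $Y_w:=\{y=\tau=0\}$ has dimension $3-k$.
\end{lem}

\begin{proof}
Choose $s$ not vanishing at $w$. By Lemma \ref{zeta}, the function $I(\tau,\delta)\prod|\tau_j|^{2\delta-2}$ is integrable near $\tau=0$ for every $\delta>0$. Thus $|F|^{2\delta}\prod|\tau_j|^{2\delta-2}\,|s|^{2/m}$ is integrable near $w$. Reading this on a log resolution and letting $\delta$ tend to $0$, we find that $(W,D+\dv(\tau_1\cdots\tau_d))$ is lc at $w$. So is the pair $(\widetilde W,\dv(y_1\cdots y_k\tau_1\cdots\tau_d))$.

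If a pair is semi-log canonical and a Cartier divisor occurs in its boundary with coefficient one, then this divisor, with the restriction of the rest of the boundary, is semi-log canonical (\cite{Ko2}, 2.3). We apply this repeatedly, in any order. It shows that $(y,\tau)$ is a regular sequence and that all the intersections are reduced.
\end{proof}

We say that $w$ is \emph{regular} if $Y_w$ is smooth. Then $\widetilde W$ is smooth and $(y,\tau)$ extends to a system of coordinates $(y_1,y_2,y_3,\tau)$. We say that $w$ has \emph{order at least $j$} if, for $s$ not vanishing at $w$ and for every neighbourhood $N$ of $w$,
$$\liminf_{\delta\to0}\ \delta^j\int_{N\cap\{\tau=0,\ F\neq0\}}|F|^{2\delta}|s_0|^{2/m}>0 .$$

\begin{lem} \label{order}
If $Y_w$ does not have rational singularities, then $w$ has order at least $k+1$.
\end{lem}

\begin{proof}
Put $\widetilde W_0:=\{\tau=0\}\subset\widetilde W$. Let $\Theta$ be a generator of its dualizing sheaf divided by $y_1\cdots y_k$, so that $s_0$ is a unit times $\Theta^m$. The iterated residue of $\Theta$ generates the dualizing sheaf of $Y_w$.

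Take a log resolution of $(\widetilde W_0,\dv(y_1\cdots y_k))$ which is an isomorphism at the generic points of $Y_w$. The strict transform $Y'$ of $Y_w$ is a resolution of $Y_w$, and $k$ polar components of $\Theta$ pass through each of its components. A reduced Cohen--Macaulay germ has rational singularities if all sections of its dualizing sheaf are holomorphic on a resolution (Kempf's criterion, see \cite{KM}, 5.12). Hence the residue has a pole on $Y'$, above any neighbourhood of the base point. So one more polar component of $\Theta$ meets $Y'$.

At a general point of this intersection, $\Theta$ has poles along $k+1$ coordinate hyperplanes and no zero, and $F$ is a unit times a monomial in the same coordinates. The integral near this point is at least $c\,\delta^{-k-1}$ with $c>0$.
\end{proof}

\begin{lem} \label{noextra}
Let $j\in\{2,3\}$, and suppose that all points of $D^{(j)}\cap\pi^{-1}(o)$ are regular. Let $w\in\pi^{-1}(o)\setminus D^{(j)}$. If $j=2$, suppose also that $\varphi(w)\notin\varphi(D^{(3)})$. Then $w$ does not have order at least $j$.
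\end{lem}

\begin{proof}
Choose $s$ not vanishing at $w$ and, if $j=2$, vanishing on $D^{(3)}$. Cover $D^{(j)}\cap\pi^{-1}(o)$ by the images of finitely many charts $(y_1,y_2,y_3,\tau)$. Let $\chi : W\to[0,1]$ be continuous, supported near $\pi^{-1}(o)$ and away from $D^{(j)}$, and equal to $1$ near $w$ and near the part of $\pi^{-1}(o)$ not covered by the charts. Write $I=I'+I''$ by inserting the factors $1-\chi$ and $\chi$.

Above the support of $\chi$, at most $j-1$ components of discrepancy $-1$ meet in $\widehat W$. By Lemma \ref{zeta}(1), $I''=O(\delta^{1-j})$ uniformly on the circle $|\tau_1|=r$, $\tau'=0$.

For all small $\tau$, we compute $I'$ with the chosen charts above $o$, and with the charts of $\widehat W$ given by transversality elsewhere. Up to a bounded term it is a finite sum of integrals
$$\int_{\C^3}\psi(y,\tau)\prod_{i\leq k}|y_i|^{2N_i\delta-2}\prod_{i>k}|y_i|^{2N_i\delta+2a_i},$$
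where $a_i>-1$ and $\psi$ is continuous with compact support. Multiply such an integral by $\delta^j$ and let $\delta\to0$. If $k<j$, it tends to $0$. If $k=j$, it tends to a constant times the integral of $\psi\prod_{i>k}|y_i|^{2a_i}$ over $\{y_1=\dots=y_k=0\}$. Both limits are uniform in $\tau$. If $k=3$ and $j=2$, then $\psi=O(|y|^{2/m})$. The region $|y|<\epsilon$ therefore contributes $O(\epsilon^{2/m})$, uniformly in $\delta$ and $\tau$, and the rest falls under the previous cases.

Hence $\delta^jI'(\tau,\delta)$ converges uniformly near $\tau=0$ to a continuous function $c(\tau)$. Lemma \ref{zeta}(2), with $\rho=0$ and $\tau'=0$, gives
$$c(0)+\limsup_{\delta\to0}\delta^jI''(0,\delta)\leq(1+\eta(r))\,\langle c\rangle_r .$$
As $r\to0$ the right-hand side tends to $c(0)$. So $\delta^jI''(0,\delta)\to0$, and $\chi=1$ near $w$.
\end{proof}

\subsection{Conclusion}

\begin{prop} \label{structure}
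Every point $w\in\pi^{-1}(o)$ is either regular, or lies on a single component of $D$ and has for $Y_w$ a Du Val singularity.
\end{prop}

\begin{proof}
If $k=3$, then $Y_w$ is a reduced point and $w$ is regular. In particular there are finitely many such points. By Lemma \ref{noextra} with $j=3$, no other point has order at least $3$. If $k=2$, the curve $Y_w$ therefore has rational singularities by Lemma \ref{order}, so it is smooth.

Let $B$ be the set of $w\in\pi^{-1}(o)$ with $k=1$ for which $Y_w$ does not have rational singularities. Rational Gorenstein surface singularities are Du Val, so it remains to prove that $B$ is empty. Lemmas \ref{order} and \ref{noextra}, with $j=2$, show that $\varphi(B)$ lies in the finite set $\varphi(D^{(3)}\cap\pi^{-1}(o))$.

Over a Zariski neighbourhood of $o$, let $W_0:=\{\tau=0\}\subset W$ and $D_0:=D|_{W_0}$. By Lemma \ref{flat}, each $\widetilde W_0$ is Cohen--Macaulay and regular in codimension one. So $(W_0,D_0)$ is a normal lc pair, locally a crepant quotient of $(\widetilde W_0,\dv(y_1\cdots y_k))$.

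Outside $D^{(2)}$, the locus where this pair is not plt is exactly $B$. Above $o$ this is inversion of adjunction (\cite{KM}, 5.20, 5.50, 5.51), and elsewhere it follows from transversality in $\widehat W$. Moreover $B$ does not accumulate at $D^{(2)}$, whose points above $o$ are regular. Thus, if $B\neq\emptyset$, it contains an lc centre $C$, and $\varphi(C)=\varphi(p)$ for some $p\in D^{(3)}\cap\pi^{-1}(o)$.

The covering at $p$ is trivial, because its group fixes the stratum $\{y=0\}$ pointwise and $W$ is smooth at the general point of this stratum. So $p$ is an snc point of $(W_0,D_0)$. Take a crepant dlt modification of $(W_0,D_0)$ which is an isomorphism over the snc locus. Its log canonical class is $\Q$-linearly trivial over $W^c$, and its fibre over $\varphi(p)$ is connected. Under these hypotheses, all minimal lc centres meeting the fibre have the same dimension (\cite{Ko1}, Theorem 4.40). One of them is $p$. Hence a stratum mapping onto $C$ contains a point where three boundary components cross. The image of this point lies in $B$ and has order at least $3$, which was excluded.
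\end{proof}

\section{The singularities $A_k$, $D_k$ and $E_k$} \label{secADE}

We call a space with a divisor \emph{locally trivial} over $\C^d$ if, at each point, the $\partial/\partial t_j$ lift to holomorphic vector fields tangent to the divisor. The flows then make the pair locally a product with $\C^d$. By averaging, this property passes to quotients by finite groups acting over $\C^d$.

\subsection{Du Val families}

A Du Val singularity is a quotient $Y=\{g=0\}\subset\C^3$ of $\C^2$. The coordinates $z_1,z_2,z_3$ are homogeneous invariants of degrees $w_1,w_2,w_3$, and $g$ is weighted homogeneous with real coefficients. Put $R:=\C[z]/(g)$. Let $q_1,\dots,q_\mu$ be a monomial basis of the Jacobian algebra, $e_i:=\deg g-\deg q_i>0$, and $g_a:=g+\sum a_iq_i$. We use three classical facts (see \cite{Sl}).
\begin{itemize}
\item[(a)] The family $\{g_a=0\}$ is versal. For $a\neq0$, its fibre has only Du Val singularities of Milnor number less than $\mu$.
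\item[(b)] Its base is the quotient of a Cartan algebra by the Weyl group, and the singular fibres lie over the image of the root hyperplanes.
\item[(c)] Automorphisms of $(Y,0)$ lift to $(\C^2,0)$, so they preserve the decreasing filtration by degree.
\end{itemize}

A \emph{Du Val family} is a flat germ $(y,t) : \mathcal{Z}\to(\C\times\C^d,0)$ which is smooth where $y\neq0$ and whose special fibre is a Du Val singularity. By (a), it has a presentation $\mathcal{Z}=\{g_{a(y,t)}(z)=0\}$ with $a(0,0)=0$. An isomorphism of Du Val families is allowed to multiply $y$ by a constant and must preserve $t$. We also allow the composites of such isomorphisms with complex conjugation.

\begin{lem} \label{roots}
In a Du Val family, $a(0,t)=0$ for all $t$. Thus $\{y=0\}\cong Y\times\C^d$.
\end{lem}

\begin{proof}
By (b), after replacing $y$ by a root, the map $a$ lifts to the Cartan algebra over $\{y\neq0\}$. The lift is bounded, so it extends. Each root then becomes a holomorphic function which vanishes at the origin and nowhere on $\{y\neq0\}$. It therefore vanishes on $\{y=0\}$.
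\end{proof}

We choose weights by the usual maximal rescaling. Set
$$\rho:=\min_i\ \operatorname{ord}_y(a_i)/e_i>0 .$$
For $0<\lambda\leq\rho$, give $z_j$, $y$, $t$ the weights $\lambda w_j$, $1$, $0$. This defines a filtration $v_\lambda$ of $\mathcal{O}_{\mathcal{Z}}$. Its graded ring is the quotient of $\C\{t\}[y,z]$ by the initial form of $g_a$, and this initial form is $g$ when $\lambda<\rho$.

\begin{lem} \label{canonical}
The number $\rho$ and the filtration $v_\rho$ do not depend on the presentation.
\end{lem}

\begin{proof}
Let $z',a',\rho'$ belong to a second presentation, and write $z'_j$ as a series in $z,y,t$. For $y=0$ and each $t$, the map $z\mapsto z'$ is an automorphism of $(Y,0)$. By (c), the terms of $z'_j$ of degree less than $w_j$ in $z$ are divisible by $y$. So there is a largest $\lambda\in(0,\rho]$ such that, for every $j$, all terms of $z'_j$ have weight at least $\lambda w_j$. Let $\zeta_j$ be the part of weight $\lambda w_j$. Modulo $y$, the map $\zeta$ is a graded automorphism of $R$ for each $t$. The other terms of $\zeta_j$ have degree less than $w_j$ in $z$.

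Consider the terms of lowest weight in the identity $g_{a'}(z')=0$. If $\lambda>\rho'$, they come only from $\sum a'_iq_i(z')$. Dividing by the lowest power of $y$ and setting $y=0$ gives a nontrivial linear relation between the $q_i$ in $R$, which is impossible. Hence $\lambda\leq\rho'$, and $g_{\bar a}(\zeta)=0$ in the graded ring, where $\bar a_i$ is the part of $a'_i$ of weight $\lambda e_i$.

Suppose $\lambda<\rho$. Put $y=1$ and fix a general $t$. Then $\zeta$ maps $Y$ to $\{g_{\bar a}=0\}$. It is an isomorphism, because it induces one between the graded rings of the increasing filtrations by degree. By (a), $\bar a=0$. By (c), $\zeta_j$ then has no term of degree less than $w_j$, which contradicts the maximality of $\lambda$.

So $\rho=\lambda\leq\rho'$ and $v_\rho(z'_j)\geq\rho w_j$. Exchanging the two presentations finishes the proof.
\end{proof}

\begin{prop} \label{ADE}
Every Du Val family has a projective modification, an isomorphism outside $\{z=y=0\}$, which is locally trivial over $\C^d$ together with the divisor of $y$. These modifications can be chosen compatibly with all isomorphisms of Du Val families.
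\end{prop}

\begin{proof}
We argue by induction on $\mu$. Extract the root of $y$ whose order is the denominator of $\rho$. Isomorphisms lift to this covering, and at the end we take the quotient by its group. So we may assume that $\rho$ is an integer.

Perform the weighted blowing-up defined by $v_\rho$. By Lemma \ref{canonical}, it is compatible with isomorphisms. Put $b_i:=a_i/y^{\rho e_i}$. Under the substitution $z_j=u^{\rho w_j}Z_j$, $y=uZ_0$, the strict transform has equation
$$g(Z_1,Z_2,Z_3)+\sum_i b_i(uZ_0,t)\,Z_0^{\rho e_i}\,q_i(Z_1,Z_2,Z_3)=0 .$$
The blowing-up is covered by finite quotients of the charts $\{Z_j=1\}$. At a point where $u=Z_0=0$, such a chart is smooth and $u,Z_0,t$ are part of a system of coordinates, because $g$ has an isolated singularity. So the blowing-up is locally trivial there.

The chart $\{Z_0=1\}$ is the family $\{g_{b(y,t)}=0\}$, which is smooth where $y\neq0$. By the choice of $\rho$, the map $b(0,t)$ is not identically zero. Lemma \ref{roots} therefore forces $b(0,0)\neq0$. By (a), the map $(y,t)$ is smooth along the special fibre, except at finitely many points where it is a Du Val family with smaller $\mu$. We apply the induction hypothesis at these points. The modifications are centred on disjoint sections over $(\C^d,0)$, so they glue.
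\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof (of Theorem \ref{main})]
We return from $\tau$ to $t$. At each $w\in\pi^{-1}(o)$, they agree modulo the square of the maximal ideal of $\widetilde W$. If $w$ is regular, $(y,t)$ is therefore a submersion and $(W,D)$ is locally trivial at $w$.

Otherwise, by Proposition \ref{structure}, $(y_1,\tau)$ is a Du Val family. By Lemma \ref{roots}, $\{y_1=0\}\cong Y_w\times\C^d$, with $\tau$ as second projection. The map $(z,\tau)\mapsto(z,t)$ is an automorphism of this germ. So $(y_1,t)$ is flat with special fibre $Y_w$, and it is a Du Val family by Thom's condition. In particular $(W,D)$ is locally trivial at the points of $\pi^{-1}(o)$ near $w$, other than $w$.

Thus local triviality fails only on a finite $\Gamma$-stable subset of $\pi^{-1}(o)$. At its points we apply Proposition \ref{ADE} to $\widetilde W$. Since $F=y_1^{N_1}$, the covering transformations and the lifts of the elements of $\Gamma$ are isomorphisms of Du Val families. Hence the modifications descend to an equivariant modification $W'$ of $W$ over a neighbourhood $U$ of $o$. It is an isomorphism over $U^\circ$, where $\{y_1=0\}$ is smooth. It is Nash, because the presentations can be chosen with algebraic power series (\cite{El}). Together with the divisor of $F$, the space $W'$ is locally trivial over $\C^d$.

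Finally, apply a functorial log resolution which does not change the snc locus (\cite{BM}), and make the divisor strict. The result $M$ is Nash and equivariant. The local trivializing flows preserve each component of the divisor, so they preserve the successive centres and lift to $M$. Hence $t$ is a submersion on $M$ and on all strata of the divisor, and $M\to U$ is a simultaneous resolution.
\end{proof}

\section{Equivariant blow-Nash triviality} \label{sectriv}

We now take $\K=\R$. For a resolution as in Theorem \ref{main}, $M$ denotes from now on its real locus, as a germ along $\sigma^{-1}(0)$, and $M_0:=M\cap\{t=0\}$. By strictness, the components $D_i$ of the divisor which have real points are real.

\begin{de}
The family $F$ is $G$-blow-Nash trivial if, for some equivariant Nash simultaneous resolution, there is an equivariant Nash isomorphism $\Phi : M_0\times(\R^d,0)\to M$ over $\R^d$ which preserves every $D_i$, satisfies $F\circ\sigma\circ\Phi(p,t)=F\circ\sigma(p)$, and induces a homeomorphism of $(\R^3\times\R^d,0)$ preserving $T$.
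\end{de}

Such a $\Phi$ preserves the multiplicities of the Jacobian determinant. So each $F_t$, for small $t$, is equivalent to $F_0$ through an equivariant blow-Nash isomorphism.

Let $\Sigma$ be the singular locus of the reduced complex hypersurface $\{F=0\}$.

\begin{theo} \label{trivial}
The family $F$ is $G$-blow-Nash trivial in each of the following cases.
\begin{enumerate}
\item $F$ satisfies Thom's condition and $\Sigma=T$.
\item $x_1F$ satisfies Thom's condition, and the hyperplane $\{x_1=0\}$ is $G$-stable, meets $\Sigma$ exactly along $T$, and is transverse to the reduced hypersurface $\{F=0\}$ outside $T$.
\end{enumerate}
\end{theo}

\begin{proof}
In the first case we apply Theorem \ref{main} to $F$. In the second, Theorem \ref{main} for the trivial group gives a simultaneous resolution of $x_1F$. It also resolves the invariant germ $x_1^2F$, which therefore satisfies Thom's condition, and we apply Theorem \ref{main} to $x_1^2F$. In both cases $\sigma$ is an isomorphism outside $\Sigma$.

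We first construct $\Phi$. This is an equivariant form of the Nash isotopy lemma of \cite{FKS}, and we use Melrose's double space (\cite{Me}). Let $\mathcal{M}$ be obtained from $M\times M$ by blowing up all the $D_i\times D_i$ and removing the strict transforms of the $D_i\times M$ and $M\times D_i$. Suppose that $p,q$ lie in a chart where the divisor is $\{y_1\cdots y_k=0\}$ and $F=\pm\prod y_i^{N_i}$. Then $\mathcal{M}$ has coordinates
$$p,\qquad\lambda_i=y_i(q)/y_i(p)\ \ (i\leq k),\qquad y_i(q)\ \ (i>k),\qquad t(q),$$
with $\lambda_i\neq0$. The diagonal lifts to $\mathcal{M}$, and $\Lambda:=F(q)/F(p)=\prod\lambda_i^{N_i}$ is an invariant Nash function. The map $(p,t(q),\Lambda)$ is a submersion along the diagonal above $\sigma^{-1}(0)$.

Embed $\mathcal{M}$ equivariantly in an orthogonal representation of $G$. For $p\in M_0$ and small $t$, consider the submanifold of points with first projection $p$, with $t(q)=t$ and with $\Lambda=1$. Take its point nearest to the diagonal point $(p,p)$, and let $\Phi(p,t)$ be the second projection of that point. By the implicit function theorem, $\Phi$ is Nash. It is equivariant, commutes with $t$ and is the identity for $t=0$, so it is an isomorphism of germs. By construction it preserves $F$ and the $D_i$.

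In the first case, $\sigma^{-1}(T)$ is the exceptional divisor, and the nontrivial fibres of $\sigma$ are its sections by the levels of $t$. So $\Phi$ and $\Phi^{-1}$ map fibres to fibres. Since $\sigma$ is proper and surjective, $\Phi$ induces a homeomorphism.

In the second case we impose one more equation. Let $E$ be the union of the exceptional components on which $x_1$ does not vanish identically, and let $h$ be an invariant Nash function on $M$ with zero set $E$. The function $\Lambda':=x_1(q)/x_1(p)$ is Nash and invariant. Let $p\in\sigma^{-1}(0)$ lie on a component $\{y_1=0\}$ of $E$. At $(p,p)$, the differential $d\Lambda$ involves $d\lambda_1$, whereas $d\Lambda'$ does not involve $d\lambda_1$ but does involve some other $d\lambda_i$. We can therefore repeat the construction in $\mathcal{M}\times\R$, with last coordinate $\xi$, adding the equation
$$\Lambda'=1+\xi\,h(p)$$
and taking the point nearest to $((p,p),0)$. The equations are independent: we have just checked this if $h(p)=0$, and otherwise the last one determines $\xi$. The new $\Phi$ also preserves $x_1$ on $E$.

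The set $\sigma^{-1}(\Sigma)$ is the union of the exceptional components and of the pairwise intersections of the strict transforms of the branches of $\{F=0\}$. So $\Phi$ preserves it, and hence preserves $\sigma^{-1}(T)=\sigma^{-1}(\Sigma)\cap\{x_1=0\}$. Every nontrivial fibre of $\sigma$ over a point outside $T$ lies in $E$. It is connected, because $\sigma$ is dominated by a sequence of blowings-up with smooth centres. Its image under $\Phi(\cdot,t)$ is a connected subset of $E$ on which $x_1$ and $t$ are constant. The map $(x_1,t)$ is finite on $\Sigma$, so this image lies in a single fibre of $\sigma$. The same argument applies to $\Phi^{-1}$, and $\Phi$ induces a homeomorphism.
\end{proof}

\begin{cor}
Let $F$ be a real Nash family of germs in three variables.
\begin{enumerate}
\item If $T\subset\Sigma$ is a stratum of a Whitney stratification of the complex hypersurface $\{F=0\}$, then $F$ is blow-Nash trivial.
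\item If the $F_t$ are $G$-invariant singular germs with constant finite Milnor number, then $F$ is $G$-blow-Nash trivial.
\end{enumerate}
\end{cor}

\begin{proof}
In the first case, a general hyperplane containing $T$ is not a limit at $0$ of hyperplanes tangent to the other strata (\cite{Te3}, Chapter V). We can choose it real and take it as $\{x_1=0\}$. It is transverse to those strata, and intersecting with it gives a Whitney stratification of $\{x_1F=0\}$ having $T$ as a stratum. In particular it meets $\Sigma$ only along $T$. Such a stratification satisfies Thom's condition (\cite{BMM}, \cite{Pa}). So Theorem \ref{trivial}(2) applies, with the trivial group.

In the second case, $\Sigma=T$ by conservation of the Milnor number, and Thom's condition holds by \cite{LS} and \cite{Te1}. So Theorem \ref{trivial}(1) applies.
\end{proof}

\begin{rem}
\begin{enumerate}
\item Thom's condition alone gives $\Phi$, but not always a homeomorphism. The family $x_1x_2^3+x_3^3+tx_2^2x_3$ is simultaneously resolved by blowing up $\{x_2=x_3=0\}$. Its real zero set is a topological manifold for $t\geq0$, and has three sheets crossing at the origin for $t<0$.
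\item Thom's condition must be imposed at complex points. The family $x_2^3+x_1^6x_2+tx_1^8$ satisfies the inequality at real points. But $8$ is the order of $F_t$ along some real arc through the origin if and only if $t\neq0$, so the family is not blow-analytically trivial.
\end{enumerate}
\end{rem}

\begin{thebibliography}{99}
\small

\bibitem{BM} E. Bierstone, P. Milman, {\it Resolution except for minimal singularities I}, Adv. Math. 231 (2012).
\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, {\it Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem{BJ} S. Boucksom, M. Jonsson, {\it Tropical and non-Archimedean limits of degenerating families of volume forms}, J. \'Ec. polytech. Math. 4 (2017).
\bibitem{BMM} J. Brian\c{c}on, P. Maisonobe, M. Merle, {\it Localisation de syst\`emes diff\'erentiels, stratifications de Whitney et condition de Thom}, Invent. Math. 117 (1994).
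\bibitem{El} R. Elkik, {\it Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. 6 (1973).
\bibitem{Bo} J. Fern\'andez de Bobadilla, {\it Topological equisingularity of function germs with 1-dimensional critical set}, arXiv:math/0603508.
\bibitem{Fi1} G. Fichou, {\it Motivic invariants of arc-symmetric sets and blow-Nash equivalence}, Compos. Math. 141 (2005).
\bibitem{Fi2} G. Fichou, {\it Blow-Nash types of simple singularities}, J. Math. Soc. Japan 60 (2008).
\bibitem{FKK} T. Fukui, S. Koike, T.-C. Kuo, {\it Blow-analytic equisingularities, properties, problems and progress}, Pitman Res. Notes Math. 381 (1998).
\bibitem{FKS} T. Fukui, S. Koike, M. Shiota, {\it Modified Nash triviality of a family of zero-sets of real polynomial mappings}, Ann. Inst. Fourier 48 (1998).
\bibitem{FP} T. Fukui, L. P\u{a}unescu, {\it Modified analytic trivialization for weighted homogeneous function-germs}, J. Math. Soc. Japan 52 (2000).
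\bibitem{FY} T. Fukui, E. Yoshinaga, {\it The modified analytic trivialization of family of real analytic functions}, Invent. Math. 82 (1985).
\bibitem{Gr} P. Griffiths, {\it Periods of integrals on algebraic manifolds III}, Publ. Math. IH\'ES 38 (1970).
\bibitem{KP} S. Koike, A. Parusi\'nski, {\it Blow-analytic equivalence of two variable real analytic function germs}, J. Algebraic Geom. 19 (2010).
\bibitem{Ko1} J. Koll\'ar, {\it Singularities of the minimal model program}, Cambridge Univ. Press, 2013.
\bibitem{Ko2} J. Koll\'ar, {\it Families of varieties of general type}, Cambridge Univ. Press, 2023.
\bibitem{KM} J. Koll\'ar, S. Mori, {\it Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
\bibitem{Kuo} T.-C. Kuo, {\it On classification of real singularities}, Invent. Math. 82 (1985).
\bibitem{La} H. Laufer, {\it Weak simultaneous resolution for deformations of Gorenstein surface singularities}, Proc. Sympos. Pure Math. 40 (1983).
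\bibitem{LS} L\^e D.~T., K. Saito, {\it La constance du nombre de Milnor donne des bonnes stratifications}, C. R. Acad. Sci. Paris 277 (1973).
\bibitem{LMS} M. Leyton-\'Alvarez, H. Mourtada, M. Spivakovsky, {\it Newton non-degenerate $\mu$-constant deformations admit simultaneous embedded resolutions}, arXiv:2001.10316.
\bibitem{Li} J. Lipman, {\it Equisingularity and simultaneous resolution of singularities}, arXiv:math/9802010.
\bibitem{Me} R. Melrose, {\it The Atiyah--Patodi--Singer index theorem}, A K Peters, 1993.
\bibitem{OAI} OpenAI, {\it Topological triviality of $\mu$-constant families of surface singularities}, preprint, September 2026, github.com/openai/math.
\bibitem{Pa} A. Parusi\'nski, {\it Limits of tangent spaces to fibres and the $w_f$ condition}, Duke Math. J. 72 (1993).
\bibitem{PP} A. Parusi\'nski, L. P\u{a}unescu, {\it Arc-wise analytic stratification, Whitney fibering conjecture and Zariski equisingularity}, Adv. Math. 309 (2017).
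\bibitem{Pr1} F. Priziac, {\it Equivariant zeta functions for invariant Nash germs}, Nagoya Math. J. 222 (2016).
\bibitem{Pr2} F. Priziac, {\it On the equivariant blow-Nash classification of simple invariant Nash germs}, arXiv:1606.00303.
\bibitem{Pro} Yu. Prokhorov, {\it Equivariant minimal model program}, Russian Math. Surveys 76 (2021).
\bibitem{Sc} W. Schmid, {\it Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).
\bibitem{Sl} P. Slodowy, {\it Simple singularities and simple algebraic groups}, Lecture Notes in Math. 815 (1980).
\bibitem{Te1} B. Teissier, {\it Cycles \'evanescents, sections planes et conditions de Whitney}, Ast\'erisque 7--8 (1973).
\bibitem{Te2} B. Teissier, {\it R\'esolution simultan\'ee I, II}, Lecture Notes in Math. 777 (1980).
\bibitem{Te3} B. Teissier, {\it Vari\'et\'es polaires II}, Lecture Notes in Math. 961 (1982).
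\bibitem{VZ} E. Viehweg, K. Zuo, {\it On the isotriviality of families of projective manifolds over curves}, J. Algebraic Geom. 10 (2001).

\end{thebibliography}

\end{document}
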